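\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\cF{\mathcal F}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\dv{\operatorname{div}}
\def\ev{\operatorname{ev}}
\def\bev{\overline{\operatorname{ev}}}
\def\bt{\mathbf t}
\def\bk{\mathbf k}

\title[Uniqueness of neckpinches with triple junctions]{Uniqueness of Neckpinches for Mean Curvature Flow with Triple Junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that multiphase mean curvature flow has a unique tangent flow wherever one tangent flow is a multiplicity one cylinder over a shrinking planar network with one cell, such as the Brakke spoon, the lens or a star. This holds in all dimensions, for weak flows past singularities, and for flows with triple junctions in higher codimension. For round cylinders the corresponding theorem is due to Colding--Minicozzi. Our cross-sections are singular and noncompact. We treat them by a logarithmic {\L}ojasiewicz inequality, derived from a Pohozaev identity that holds for varifolds.
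\end{abstract}

\maketitle

\section{Introduction}

A singularity of mean curvature flow is studied through its tangent flows, the limits of parabolic dilations about the singular point. These limits come from compactness, so they could in principle depend on the sequence of scales. At a neckpinch, for example, the axis of the neck might turn forever. Colding--Minicozzi \cite{CM15} ruled this out for round cylinders, and deduced a structure theorem for the singular set \cite{CM16}.

We consider the same question for flows with \emph{triple junctions}, which include the motion of grain boundaries. When a thin tubular grain pinches off, the walls between its neighbours stay attached to it. The natural model is then $\Gamma\times\R^{n-1}$, where $\Gamma$ is a shrinking network.

By a \emph{regular shrinker} we mean a connected embedded network $\Gamma\subset\R^p$, other than a line, with finitely many edges. Each edge solves $\bk+z^\perp/2=0$, where $\bk$ is the curvature vector, and is either compact or a half-line. Edges end only at triple junctions with angles of $120^\circ$. We say that $\Gamma$ has \emph{one cell} if it is planar and consists of a simple closed curve with a half-line attached at each corner. Such shrinkers were classified by Chen--Guo \cite{CG07}. They include the circle, the Brakke spoon, the lens, the fish and the stars; see \cite{MNPS}. Our main result covers all of them.

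\begin{theorem}\label{thm:main}
Let $n\ge2$, and consider an $n$-dimensional integral Brakke flow in $\R^N$, with bounded area ratios, of one of the following kinds:
\begin{enumerate}
\item a smooth flow with triple edges, in the sense of \cite{SW20};
\item a flow with multiphase cluster structure, in the sense of \cite{ST25}, such as those constructed in \cite{KT17,ST21};
\item a flow of currents mod $3$, in the sense of \cite{ST25}.
\end{enumerate}
Suppose that one tangent flow at a point is $\sqrt{-t}\,(\Gamma\times\R^{n-1})$, $t<0$, with multiplicity one, where $\Gamma$ is a regular shrinker with one cell. Then every tangent flow at that point equals this one for $t<0$. In particular, neither the axis nor the position of $\Gamma$ about the axis depends on the sequence of scales.
\end{theorem}

The proof uses just one property of these flows, the $\epsilon$-regularity theorem at a static triple junction (Definition \ref{def:reg}). It uses just one property of $\Gamma$, which we call \emph{nonresonance}: the eigenvalue $\frac12$ of the stability operator comes only from translations (Definition \ref{def:nonres}). The general statement is as follows.

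\begin{theorem}\label{thm:general}
Let $\Sigma=\Gamma\times\R^{n-1}$, where $n\geq2$ and $\Gamma$ is a nonresonant regular shrinker. Suppose that a junction regular flow has the multiplicity one tangent flow $\sqrt{-t}\,\Sigma$ at $X_0$. Then the rescaled flow $\nu_\tau$ about $X_0$ converges to $\Sigma$. In the metric \eqref{eq:d}, we have $d(\nu_\tau,\Sigma)\le C(\log\tau)^{-1/2}$ for large $\tau$.
\end{theorem}

The estimates are uniform in the base point, so they also constrain nearby singularities. Write $x=(z,y)$, with $y$ the coordinate along the axis.

\begin{corollary}\label{cor:lip}
In the setting of Theorem \ref{thm:general}, suppose that $\Gamma$ has a curved edge. For each $\eta>0$ there is a spacetime neighbourhood of $X_0$ in which any two points of Gaussian density at least $\Theta(X_0)$ satisfy
\[
|z-z'|+|t-t'|^{1/2}\le\eta\,|y-y'|.
\]
Hence these points lie in a Lipschitz graph over the axis, and form a set of finite $(n-1)$-dimensional parabolic Hausdorff measure.
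\end{corollary}

We do not treat higher multiplicity or degenerate networks, and we do not know whether every regular shrinker with several cells is nonresonant. The rate in Theorem \ref{thm:general} is not expected to be sharp.

\subsection{Background and history}

Simon \cite{Sim83} introduced {\L}ojasiewicz inequalities as a tool for proving uniqueness of blowups. For mean curvature flow, multiplicity one tangent flows are unique when the shrinker is closed (Schulze \cite{Sch14}), a round cylinder (Colding--Minicozzi \cite{CM15,CM19}), asymptotically conical (Chodosh--Schulze \cite{CS21}), or a cylinder over an Abresch--Langer curve (Zhu \cite{Zhu20}). Ghosh gave another proof for round cylinders \cite{Gho25} and treated half-cylinders at a free boundary \cite{Gho26}. Recent preprints cover cylinders over certain minimal cones \cite{FH26}, and the first singular time of closed embedded surfaces in $\R^3$ \cite{OAI26}. None of these models has a triple junction.

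Brakke \cite{Bra78} designed his weak flows with grain boundaries in mind. Short-time existence with triple edges was proved by Depner--Garcke--Kohsaka \cite{DGK14} and Schulze--White \cite{SW20}. Global multiphase flows were constructed by Kim--Tonegawa \cite{KT17} and Stuvard--Tonegawa \cite{ST21}. Regularity near the static triple junction, and hence uniqueness of that tangent flow, is due to \cite{TW16,SW20,ST25}.

For planar networks, uniqueness of blowups is posed as an open problem by Mantegazza--Novaga--Pluda--Schulze \cite[Section 8]{MNPS}. Pluda--Pozzetta \cite{PP22} proved it for compact nondegenerate blowups. In dimension $n\ge2$ we know of no earlier uniqueness theorem for a non-static tangent flow with triple junctions.

\subsection{Proof strategy}

Let $\delta^2$ be the Gaussian area lost by the rescaled flow over a time interval of fixed length. We show that, near $\Sigma$, the Gaussian area exceeds that of $\Sigma$ by at most $C\delta|\log\delta|^{-3/2}$. This is weaker than the usual {\L}ojasiewicz inequality, but the power of the logarithm is large enough to give the flow finite length.

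The first step is to control the dependence on $y$. Every shrinker satisfies
\[
\int(|x|^2-2n)\,|e^\perp|^2\,e^{-|x|^2/4}=0
\]
for each constant vector $e$. This is a counterpart of the Pohozaev identity of Giga--Kohn \cite{GK85} for the semilinear heat equation. It follows from the first variation formula alone, so junctions contribute nothing to it. It keeps the tilt $|e^\perp|^2$ from escaping to infinity, and it shows that Jacobi fields of degree at least two in $y$ are obstructed. For smooth cylinders, a second order obstruction of this kind is central to \cite{CM19,Zhu20}. With nonresonance, we find that a typical time slice is within $C\delta^{1/2}$ of a cylinder over a broken geodesic network.

This estimate and $\epsilon$-regularity make the slice a graph over a ball of radius almost $2|\log\delta|^{1/2}$. There we use the classical {\L}ojasiewicz inequality for the length of broken geodesic networks. The area outside the ball is too large to discard. Instead of enlarging the ball by iteration, as in \cite{CM15}, we compute the outer area with two more first variation identities. Their error terms account for the logarithm.

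\subsection*{Overview of the paper}

Section \ref{s:prelim} fixes notation and states the regularity results that we use. Section \ref{s:cross} describes graphs over $\Sigma$ and the reduction to finite dimensions. We prove the splitting estimate in Section \ref{s:split}, extend the graph in Section \ref{s:ext}, and estimate the Gaussian area in Section \ref{s:area}. The main results are proved in Section \ref{s:final}. Appendix \ref{a:nonres} shows that shrinkers with one cell are nonresonant, and Appendix \ref{a:discrete} sums the discrete inequality.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}

Put $m=n-1$ and $x=(z,y)\in\R^p\times\R^m=\R^N$, and let $e_1,\dots,e_m$ be the standard basis of $\R^m$. We use the weights
\[
\rho=(4\pi)^{-n/2}e^{-|x|^2/4},\qquad \rho_1=(4\pi)^{-1/2}e^{-|z|^2/4},\qquad d\gamma=(4\pi)^{-m/2}e^{-|y|^2/4}\,dy .
\]
The Gaussian area is $F(M)=\int_M\rho$, and $\|\cdot\|$ is the $L^2$ norm with weight $\rho$. Sets are identified with their area measures, and varifolds with their weights.

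Let $M$ be an integral $n$-varifold with bounded area ratios and mean curvature $\mathbf H$. By Brakke's perpendicularity theorem \cite{Bra78}, $\phi=\mathbf H+x^\perp/2$ is normal. Write $\dv_\rho X=\dv_MX-\frac12\langle x,X\rangle$. If $\|\phi\|<\infty$, then
\begin{equation}\label{eq:fv}
\int_M(\dv_\rho X)\,\rho=-\int_M\langle\phi,X^\perp\rangle\rho
\end{equation}
for every $C^1$ field $X$ such that $X$ and $DX$ grow polynomially.

\subsection{Flows and rescaling}

A \emph{flow} is an integral Brakke flow $\mu_t$ in $\R^N$ with $\mu_t(B_s(x))\le\Lambda s^n$ for all $x,s,t$. A \emph{copy} of it is its image under a spacetime translation, a rotation and a parabolic dilation. The rescaled flow about $(x_0,t_0)$ is $\nu_\tau=e^{\tau/2}(\mu_{t_0-e^{-\tau}}-x_0)$. For $f\ge0$ with bounded $C^1$ norm, Brakke's inequality becomes
\begin{equation}\label{eq:brakke}
\int f\rho\,d\nu_\tau\Big|_{\tau_1}^{\tau_2}\le\int_{\tau_1}^{\tau_2}\!\!\int\big(\langle Df,\phi\rangle-f|\phi|^2\big)\rho\,d\nu_\tau\,d\tau .
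\end{equation}
For $f=1$ this is Huisken's monotonicity formula \cite{Hui90,Ilm95}, and $F(\nu_\tau)$ decreases to the Gaussian density $\Theta(x_0,t_0)$.

On measures with the given area bound, weak convergence is metrised by
\begin{equation}\label{eq:d}
d(\nu,\nu')=\sup\Big\{\int f\rho\,d(\nu-\nu') : |f|+|Df|\le1\Big\}.
\end{equation}
Note that $|F(\nu)-F(\nu')|\le d(\nu,\nu')$. Applying \eqref{eq:brakke} to $1\pm f$ and using Cauchy--Schwarz gives
\begin{equation}\label{eq:speed}
d(\nu_{\tau_1},\nu_{\tau_2})\le C\big(F(\nu_{\tau_1})-F(\nu_{\tau_2})\big)^{1/2}\qquad\text{for }0\le\tau_2-\tau_1\le3 .
\end{equation}

\subsection{Regularity at triple junctions}

Let $\mathbf Y$ be a union of three $n$-dimensional half-planes meeting at $120^\circ$ along a subspace.

\begin{definition}\label{def:reg}
A flow is \emph{junction regular} if there are $\alpha,c\in(0,1)$ such that the following holds for every $\eta>0$. Whenever a copy of the flow is sufficiently close, as a Brakke flow on $B_1\times(-1,1)$, to the static multiplicity one flow $\mathbf Y$, its support at time $0$ in $B_c$ consists of three sheets with a common boundary. These sheets are smooth in the interior, and are $\eta$-close to those of $\mathbf Y$ in $C^{1,\alpha}$ up to the boundary.
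\end{definition}

\begin{theorem}[\cite{SW20,ST25}]\label{thm:reg}
The flows listed in Theorem \ref{thm:main} are junction regular.
\end{theorem}

Case (1) is the local regularity theorem of Schulze--White. Cases (2) and (3) are the $\epsilon$-regularity theorem of Stuvard--Tonegawa, together with their verification of its structural hypothesis (A6) for these two classes.

\begin{lemma}\label{lem:local}
Let $\mu^i_t$ be copies of a junction regular flow, with $\mu^i_{-1}$ integral and having mean curvature in $L^2_{\rm loc}$. Suppose that for $t$ near $-1$ they converge to $\sqrt{-t}\,\Sigma$ or to a static plane, with multiplicity one, or to the empty flow. Then on each compact set, for large $i$, the slice $\mu^i_{-1}$ has multiplicity one and converges sheet by sheet in $C^{1,\alpha/2}$. In the last case it is empty there.
\end{lemma}

\begin{proof}
The supports converge by the clearing out lemma. At each point of the limit, apply either Brakke's regularity theorem \cite{Bra78,KaT14} or Definition \ref{def:reg} at a small fixed scale. This gives $C^{1,\alpha}$ bounds, hence convergence in $C^{1,\alpha/2}$. Since $\mathbf H$ is normal, testing the first variation with tangential fields shows that the multiplicity is constant on each sheet. It equals one because the measures converge.
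\end{proof}

\section{Graphs over the cylinder}\label{s:cross}

Fix a regular shrinker $\Gamma$ and put $\Sigma=\Gamma\times\R^m$. Points of $\Sigma$ are written $(\theta,y)$. At a junction, we parametrise the three edges by arclength $s\ge0$ from the junction, with unit tangents $\bt_j(s)$.

\subsection{The stability operator}

On normal fields along an edge with unit tangent $\bt$, let
\[
Lu=\nabla_s^\perp\nabla_s^\perp u-\tfrac12\langle z,\bt\rangle\nabla^\perp_su+\langle u,\bk\rangle\bk+\tfrac12u .
\]
An \emph{eigenfield} with eigenvalue $\mu$ is a normal field $u\in L^2(\rho_1)$, smooth on each edge, such that $Lu=\mu u$ and at each junction there is a vector $V$ with
\begin{equation}\label{eq:junction}
u_j=V^{\perp_j}\quad(j=1,2,3),\qquad \sum_j\big(\nabla_s^\perp u_j+\langle V,\bt_j\rangle\bk_j\big)=0 .
\end{equation}
For $e\in\R^p$, the translation field $e^\perp$ is an eigenfield with eigenvalue $\frac12$.

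\begin{definition}\label{def:nonres}
$\Gamma$ is \emph{nonresonant} if every eigenfield with eigenvalue $\frac12$ is a translation field.
\end{definition}

\subsection{Admissible fields}

The edges of $\Gamma$ are geodesics of the analytic metric $\rho_1^2\,|dz|^2$. Fix $r_0$ so large that all bounded edges and junctions lie in $B_{r_0-3}$. Choose a finite set of \emph{nodes}, consisting of the junctions, the points of $\Gamma\cap\partial B_{r_0-2}$, and further points of $\Gamma\cap B_{r_0-2}$. We take enough of them that each arc between consecutive nodes lies in a convex normal ball of the metric. Let $s_0$ be less than half the Euclidean length of each such arc. Set
\[
r=\max(|\theta|,r_0),\qquad \Omega(K)=\{(\theta,y)\in\Sigma: r^2+|y|^2<K^2\}.
\]

Moving a junction requires tangential displacement. As in \cite{DGK14,PP22}, we let the normal part determine it. At a junction, the map $V\mapsto\sum_jV^{\perp_j}$ is invertible; call its inverse $\mathsf S$. Fix a cutoff $\eta_0$ supported in $[0,s_0)$ with $\eta_0(0)=1$. A continuous field $U:\Gamma\to\R^p$ is \emph{admissible} if near each junction
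\begin{equation}\label{eq:gauge}
\langle U_j(s),\bt_j(s)\rangle=\eta_0(s)\Big\langle\mathsf S\sum_kU_k^\perp(s),\bt_j(s)\Big\rangle\qquad(0\le s\le s_0),
\end{equation}
and $U$ is normal elsewhere. A field on $\Sigma$ is admissible if almost all its slices $U(\cdot,y)$ are.

Admissibility is preserved under multiplication by functions of $(r,y)$. A normal field satisfying the first condition in \eqref{eq:junction} is the normal part of a unique admissible field. On each set $\{r\le K\}\subset\Gamma$, admissible fields satisfy
\begin{equation}\label{eq:normal}
\int|U|^2\rho_1\le C\int|U^\perp|^2\rho_1,\qquad \int|\partial_sU|^2\rho_1\le C\int\big(|(\partial_sU)^\perp|^2+|U|^2\big)\rho_1 .
\end{equation}

Let $\zeta_0$ be a cutoff equal to $0$ on $[0,r_0]$ and to $1$ on $[r_0+1,\infty)$. The \emph{graph} of $U$ is the image of $(\theta,y)\mapsto(\Phi,y)$, where
\[
\Phi=\big(1+\zeta_0(|\theta|)\,|U|^2/r^2\big)^{-1/2}(\theta+U).
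\]
Thus $|\Phi|=|\theta|$ for $|\theta|\ge r_0+1$, and the Gaussian weight is unchanged there.

A union of sheets that is locally close to $\Sigma$ in $C^{1,\alpha/2}$ is the graph of a unique small admissible field, with comparable norm. Indeed, near a junction write $U_j(s)=\tilde c_j(\sigma_j)-c_j(s)$, where $c_j$ and $\tilde c_j$ parametrise the old and new edges in a slice. Then \eqref{eq:gauge} is a system for $(\sigma_1,\sigma_2,\sigma_3)$ whose Jacobian at $\Sigma$ is the identity, and which is solved by $\sigma=0$ at $s=0$. The implicit function theorem applies.

\subsection{First and second variation}

Write $JU=(U/r,\partial_sU,\nabla_yU)$. The Gaussian area of the graph is $\int_\Sigma\cF(JU)\rho$. The integrand $\cF$ also depends on $\theta$, and it is even in $\nabla_yU$. For $|JU|$ small, its derivatives in $JU$ are bounded uniformly in $\theta$, since far out on each half-line $\cF$ is independent of $\theta$.

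Let $B(V,V')=\int_\Sigma\cF''(0)(JV,JV')\rho$, and let $B_\Gamma$ be the corresponding form on $\Gamma$. Expanding the Gram determinant gives
\begin{equation}\label{eq:B}
B(V,V')=\int B_\Gamma(V,V')\,d\gamma+\int_\Sigma\langle\nabla_yV^\perp,\nabla_yV'^\perp\rangle\rho .
\end{equation}
The principal part of $B_\Gamma$ is $|(\partial_sV)^\perp|^2$. So \eqref{eq:normal} gives, for admissible $V$,
\begin{equation}\label{eq:garding}
B(V,V)\ge c\|JV\|^2-C\|V\|^2 .
\end{equation}
If $V$ is smooth on each edge and $V'$ has compact support, linearising the first variation of length gives
\[
B_\Gamma(V,V')=-\int_\Gamma\langle LV^\perp,V'\rangle\rho_1-\sum_{\text{junctions}}\rho_1\Big\langle\sum_j(\partial_sV_j)^\perp,V'\Big\rangle .
\]
After one integration by parts this extends to $V\in H^1_{\rm loc}$. Consequently, if an admissible $V\in H^1(\rho_1)$ satisfies $B_\Gamma(V,V')=-\mu\int\langle V^\perp,V'^\perp\rangle\rho_1$ for all admissible test fields, then $V^\perp$ is an eigenfield with eigenvalue $\mu$.

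We call $M$ \emph{graphical} over $\Omega\subset\Sigma$ if the graph of some admissible $U$ over $\Omega$, with $|JU|$ small, is an open subset of $\operatorname{spt}M$ of multiplicity one. Formula \eqref{eq:fv} then holds for Lipschitz fields supported in the graph, by extension and mollification. Hence
\begin{equation}\label{eq:weak}
\Big|\int_\Sigma\cF'(JU)JV\rho\Big|\le C\|\phi\|\,\|V\|
\end{equation}
for admissible $V\in H^1$ compactly supported in $\Omega$. Since $e_l+\partial_{y_l}\Phi$ is tangent to $M$, we also have
\begin{equation}\label{eq:tilt}
e_l^\perp=-(\partial_{y_l}U)^\perp+O(|JU||\nabla_yU|).
\end{equation}
Here the projection on the left is normal to $M$, and that on the right is normal to $\Sigma$.

\subsection{Broken geodesic networks}

Let $\ev(V)$ be the list of values of an admissible field at the nodes. It ranges over a finite dimensional space. For fields on $\Sigma$ put $\bev(V)=\int\ev(V(\cdot,y))\,d\gamma$. The trace inequality gives $\int|\ev(V)|\,d\gamma\le C\|JV\|$.

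Given a small $a$ in this space, displace the nodes by $a$. Join consecutive nodes by short geodesics, and continue the outermost nodes by radial half-lines. Call the resulting network $\Gamma_a$. It is the graph of a piecewise smooth field $U_a$ with $\ev(U_a)=a$, and the $a$-derivatives of $JU_a$ are bounded on $\Gamma$.

The length $\cE(a)=\int_{\Gamma_a}\rho_1$ is real analytic, with $\cE(0)=F(\Sigma)$ and $\nabla\cE(0)=0$. By {\L}ojasiewicz's gradient inequality \cite{Loj65}, there is $\vartheta>0$ such that
\begin{equation}\label{eq:loj}
|\cE(a)-F(\Sigma)|\le C|\nabla\cE(a)|^{1+\vartheta}\qquad\text{for small }a .
\end{equation}
The first variation of $\Gamma_a$ along $V$ depends only on $\ev(V)$. Evaluating it on the $a$-derivatives of $U_a$, and using that $\cF$ is even in $\nabla_yU$, we find
\begin{equation}\label{eq:model}
\int_\Sigma\cF'(JU_a)JV\rho=\nabla\cE(a)\cdot\bev(V).
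\end{equation}

\section{The splitting estimate}\label{s:split}

From now on $\Gamma$ is nonresonant, and we fix a junction regular flow. Sections \ref{s:split}--\ref{s:area} prove the following inequality.

\begin{theorem}\label{thm:loj}
There are $\epsilon,C>0$ with the following property. Let $\nu_\tau$ be the rescaled flow about any point, and let $0<\delta\le\epsilon$. If $d(\nu_\tau,\Sigma)\le\epsilon$ on $[T,T+3]$ and $F(\nu_T)-F(\nu_{T+3})\le\delta^2$, then
\[
F(\nu_{T+3})-F(\Sigma)\le C\delta\,|\log\delta|^{-3/2}.
\]
\end{theorem}

\subsection{Reduction to a sequence}

If the theorem fails, there are counterexamples with $\epsilon=1/i$ and $C=i$. In each, choose a time in $[T+1,T+2]$ at which the slice is integral and $\|\phi\|\le\delta_i$, and translate this time to $0$. We obtain rescaled flows of copies of the given flow such that, omitting the index $i$,
\begin{equation}\label{eq:seq}
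\delta\to0,\qquad\sup_{|\tau|\le1}d(\nu_\tau,\Sigma)\to0,\qquad F(\nu_{-1})-F(\nu_1)\le\delta^2,
\end{equation}
and $M=\nu_0$ has $\|\phi\|\le\delta$. By monotonicity, it suffices to prove that along any such sequence
\begin{equation}\label{eq:goal}
|F(M)-F(\Sigma)|\le C\delta R^{-3},\qquad\text{where }e^{-R^2/4}=\delta .
\end{equation}
Until the end of Section \ref{s:area}, constants are independent of $i$, and all assertions are for large $i$.

By Lemma \ref{lem:local}, on each compact set $M$ is the graph of a field $U$ tending to zero in $C^{1,\alpha/2}$. The bilinear form $\int_M\langle e^\perp,e'^\perp\rangle\rho$ on $\R^N$ therefore converges to that of $\Sigma$, whose kernel is exactly $\R^m$. After rotations tending to the identity, $\R^m$ is spanned by eigenvectors of this form. Thus
\begin{equation}\label{eq:orth}
\int_M\langle e_l^\perp,e^\perp\rangle\rho=0\qquad\text{for all }e\in\R^p,\ 1\le l\le m .
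\end{equation}
In these coordinates, let $a$ be the mean of $\ev(U(\cdot,y))$ over $|y|<1$, so that $a\to0$. Put
\[
v=U-U_a,\qquad\lambda=\nabla\cE(a),\qquad w^2=\sum_l|e_l^\perp|^2,\qquad W^2=\int_Mw^2\rho .
\]
For a sufficiently large fixed $K_0$, as required in Lemmas \ref{lem:ends} and \ref{lem:weighted}, set
\[
\cN^2=W^2+\int_{\Omega(K_0)}|v|^2\rho+|\lambda|^2 .
\]
We will show that $\cN^2\le C\delta$.

\subsection{Estimates at infinity}

The next two lemmas need no regularity of $M$ outside a compact set.

\begin{lemma}\label{lem:pohozaev}
We have $\int_M|x|^2w^2\rho\le2nW^2+C\delta$.
\end{lemma}

\begin{proof}
Let $q=|x|^2-2n$ and $f=y_l^2-2$. Then $\dv_\rho Dq=-q$ and $\dv_\rho Df=-f-2|e_l^\perp|^2$. Therefore
\[
\dv_\rho(q\,Df-f\,Dq)=-2q\,|e_l^\perp|^2 .
\]
Apply \eqref{eq:fv} and sum over $l$.
\end{proof}

Fix disjoint narrow cones $\mathcal K_j\subset\R^p$ about the ends of $\Gamma$. Let $b_j\in\mathcal K_j$ be the unit directions of the half-lines of $\Gamma_a$, and let $\pi_j$ be the projection of $\R^N$ orthogonal to $\R b_j\times\R^m$. Choose a smooth $2$-homogeneous function $G(z)$ on $\R^p\setminus\{0\}$, with $|D^2G|\le C$, that equals $|\pi_jz|^2$ on $\mathcal K_j$ and is at least $c|z|^2$ outside the cones.

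On $M$, let $\beta^2=\operatorname{tr}_M\pi_j$ where $z\in\mathcal K_j$, and let $\beta=1$ elsewhere. Then $|b_j^\perp|\le\beta$ over $\mathcal K_j$. Writing $\hat z=z/|z|$, we have
\begin{equation}\label{eq:G}
\dv_MDG\ge2\beta^2-\frac{CG}{|z|^2},\qquad|\nabla^MG|\le C\beta\sqrt G,\qquad|\hat z^\perp|\le\beta+\frac{\sqrt G}{|z|},
\end{equation}
and $|DG|\le C\sqrt G$.

\begin{lemma}\label{lem:ends}
We have
\[
\int_{M\cap\{|z|\ge r_0+2\}}\big(|x|^4G+|z|^2\beta^2\big)\rho\le C(\cN^2+\delta).
\]
\end{lemma}

\begin{proof}
All integrals are over $M$. Let $\xi(|z|)$ be smooth, vanish for $|z|\le r_0$, and equal $|z|$ for $|z|\ge r_0+1$. Use \eqref{eq:fv} first with $X=\xi^2DG$, noting that $\langle x,DG\rangle=2G$, and then with $X=\xi^2Gz$. By \eqref{eq:G} and Young's inequality,
\[
\int\xi^2\beta^2\rho\le C\int_{|z|\ge r_0}|z|^2G\rho+C\delta,\qquad
\int\xi^2|z|^2G\rho\le C\int_{|z|\ge r_0}|z|^2G\rho+C\int\xi^2\beta^2\rho+C\delta .
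\]
Absorbing the region $|z|\ge r_1$, for a large fixed $r_1$, gives
\begin{equation}\label{eq:zmoment}
\int_{|z|\ge r_0+1}\big(|z|^4G+|z|^2\beta^2\big)\rho\le C\int_{r_0\le|z|\le r_1}G\rho+C\delta .
\end{equation}

Next let $g=\zeta(|z|)^2G$, where $\zeta$ is a fixed cutoff that vanishes near $0$ and is constant near infinity. Then $|Dg|\le C\sqrt g$. As $Dg$ is orthogonal to $y$,
\[
|\langle\nabla^Mg,y\rangle|=|\langle Dg,y^\perp\rangle|\le C\sqrt g\,|y|\,w .
\]
Use \eqref{eq:fv} with $X=g\,(1+|y|^2)\,y$. Young's inequality and Lemma \ref{lem:pohozaev} give, for a large fixed $r_2$,
\begin{equation}\label{eq:ymoment}
\int(1+|y|^4)\,g\rho\le C\int_{|y|\le r_2}g\rho+C(W^2+\delta).
\end{equation}

First take $\zeta=1$ on $[r_0,r_1]$, with support in $[r_0-1,r_1+1]$. The integral on the right of \eqref{eq:ymoment} is then over a compact set, on which $M$ is a graph and $G\le C|v|^2$. So the right side of \eqref{eq:zmoment} is at most $C(\cN^2+\delta)$. Now apply \eqref{eq:ymoment} again, with $\zeta=0$ on $[0,r_0+1]$ and $\zeta=1$ on $[r_0+2,\infty)$.
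\end{proof}

\subsection{Estimates on the graph}

Subtracting \eqref{eq:model} from \eqref{eq:weak} gives
\begin{equation}\label{eq:v}
\int_\Sigma\cA(Jv,JV)\rho+\lambda\cdot\bev(V)=O(\delta\|V\|),\qquad\cA=\int_0^1\cF''(JU_a+tJv)\,dt .
\end{equation}
Since $\cA$ is symmetric, for any cutoff $\xi(r,y)$ we have
\begin{equation}\label{eq:ims}
\cA\big(JV,J(\xi^2V)\big)=\cA\big(J(\xi V),J(\xi V)\big)+O(|\nabla\xi|^2|V|^2).
\end{equation}

\begin{lemma}\label{lem:weighted}
Suppose that $M$ is graphical over $\Omega(K)$, with $\sup|JU|\to0$, where $K\ge K_0+1$ may depend on $i$. Then, with $C$ independent of $K$,
\[
\int_{\Omega(K-1)}\big((1+|x|^4)|v|^2+|Jv|^2\big)\rho\le C(\cN^2+\delta).
\]
\end{lemma}

\begin{proof}
We first bound the term without derivatives, on all of $\Omega(K)$. Where $r\ge r_0+2$, the graph map preserves $|x|$ and $|v|^2\le CG$, so Lemma \ref{lem:ends} applies.

For the remaining part, let $h$ be defined on a centred ball $B\subset\R^m$. The field $|h|^2(1+|y|^2)y$ points outward on $\partial B$, so the divergence theorem gives, for a dimensional constant $r_3$,
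\[
\int_B(1+|y|^4)|h|^2d\gamma\le C\int_{B\cap B_{r_3}}|h|^2d\gamma+C\int_B(1+|y|^2)|\nabla h|^2d\gamma .
\]
Apply this to $h=v(\theta,\cdot)$ and integrate over $r\le r_0+2$. Since $\nabla_yv=\nabla_yU$, the last term is controlled by \eqref{eq:normal}, \eqref{eq:tilt} and Lemma \ref{lem:pohozaev}.

Finally, take $V=\xi^2v$ in \eqref{eq:v}, where $\xi$ cuts off between $\Omega(K-1)$ and $\Omega(K)$. As $\cA\to\cF''(0)$ uniformly, \eqref{eq:ims} and \eqref{eq:garding} give
\[
c\|J(\xi v)\|^2\le C\int_{\Omega(K)}|v|^2\rho+C|\lambda|\,\|J(\xi v)\|+C\delta^2 .
\]
This bounds the term $|Jv|^2$.
\end{proof}

\subsection{Proof of the splitting estimate}

\begin{proposition}\label{prop:split}
We have $\cN^2\le C\delta$.
\end{proposition}

\begin{proof}
Suppose instead that $\delta/\cN^2\to0$ along a subsequence.

\textbf{Step 1: The linearised limit.} By Lemma \ref{lem:weighted}, we may assume that $v/\cN\to\hat v$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, and that $\lambda/\cN\to\hat\lambda$. The limit is admissible and lies in $H^1(\rho)$. The convergence is in fact strong in $H^1_{\rm loc}$: test \eqref{eq:v} with $\xi^2(v/\cN-\hat v)$, and use \eqref{eq:ims} and \eqref{eq:garding}. Passing to the limit in \eqref{eq:v} and removing cutoffs,
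\begin{equation}\label{eq:limit}
B(\hat v,V)+\hat\lambda\cdot\bev(V)=0\qquad\text{for all admissible }V\in H^1(\rho).
\end{equation}

Let $\omega_l=\partial_{y_l}\hat v^\perp$ and $|\omega|^2=\sum_l|\omega_l|^2$. By \eqref{eq:tilt}, $e_l^\perp/\cN\to-\omega_l$ in $L^2_{\rm loc}$. By Lemma \ref{lem:pohozaev}, no part of $\int w^2\rho/\cN^2$ escapes to infinity. Hence
\begin{equation}\label{eq:norm}
\|\omega\|^2+\int_{\Omega(K_0)}|\hat v|^2\rho+|\hat\lambda|^2=1 .
\end{equation}
From Lemma \ref{lem:pohozaev} with Fatou's lemma, and from \eqref{eq:orth}, we also obtain
\begin{equation}\label{eq:constraints}
\int_\Sigma(|x|^2-2n)|\omega|^2\rho\le0,\qquad\int_\Sigma\langle\omega_l,e^\perp\rangle\rho=0\quad(e\in\R^p).
\end{equation}

\textbf{Step 2: The limit is independent of $y$.} Expand $\hat v=\sum_Iv_I(\theta)h_I(y)$ in Hermite polynomials, so that $(\Delta-\frac12y\cdot\nabla)h_I=-\frac{|I|}2h_I$. For $I\ne0$, \eqref{eq:B} and \eqref{eq:limit} show that $v_I^\perp$ is an eigenfield with eigenvalue $|I|/2$. By \eqref{eq:normal} and \eqref{eq:garding}, only finitely many of these are nonzero. Those with different values of $|I|$ are orthogonal in $L^2(\rho_1)$, because $B_\Gamma$ is symmetric.

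Write $\omega_l=\sum_{k\ge0}\omega_{l,k}$ according to Hermite degree. The term $\omega_{l,0}$ is an eigenfield with eigenvalue $\frac12$, so it is a translation field by nonresonance. It vanishes by the second relation in \eqref{eq:constraints}.

If $h$ is a combination of Hermite polynomials of degree exactly $k$, integration by parts gives
\[
\int(|y|^2-2m)h^2\,d\gamma=4\int h\,(y\cdot\nabla h)\,d\gamma=4k\int h^2\,d\gamma .
\]
For each fixed $y$, the fields $\omega_{l,k}$ with different $k$ are orthogonal on $\Gamma$. Since only $k\ge1$ occurs, $\int(|y|^2-2m)|\omega|^2\rho\ge4\|\omega\|^2$. As $n=m+1$, the first relation in \eqref{eq:constraints} now gives
\[
0\ge\int_\Sigma(|z|^2+2)|\omega|^2\rho .
\]
So $\omega=0$, and $\hat v$ is independent of $y$ by \eqref{eq:normal}.

\textbf{Step 3: The limit vanishes.} The choice of $a$ gives $\ev(\hat v)=0$. By \eqref{eq:limit}, $L\hat v^\perp=0$ away from the nodes. The arcs between nodes have no conjugate points, so $\hat v^\perp$ vanishes on them.

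Beyond the last node of a half-line, with $s=|\theta|$, the equation is $u''-\frac s2u'+\frac12u=0$. Its solutions are spanned by $s$ and a function growing like $s^{-2}e^{s^2/4}$. The second is not in $L^2(\rho_1)$, and the first does not vanish at the node. Thus $\hat v=0$. Then $\hat\lambda=0$ by \eqref{eq:limit}, which contradicts \eqref{eq:norm}.
\end{proof}

\section{The extension step}\label{s:ext}

Recall that $e^{-R^2/4}=\delta$. The estimates above make the flow almost invariant under certain translations, out to a radius just below $R$. This lets us transport the convergence from a fixed compact set.

\begin{proposition}\label{prop:ext}
Fix $\kappa\in(0,1)$. Then $M$ is graphical over $\Omega(\kappa R)$, and coincides with the graph in $B_{\kappa R-1}$. The field $v$ tends to zero uniformly in $C^{1,\alpha/2}$ on each of the pieces into which the nodes divide $\Omega(\kappa R)$. Moreover,
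\begin{equation}\label{eq:H1}
\int_{\Omega(\kappa R)}\big((1+|x|^4)|v|^2+|Jv|^2\big)\rho\le C\delta .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\kappa<\kappa_1<\kappa_2<1$ and $f\in C^1_c(\R^N)$. For $|q|\le\kappa_2R$, put $f_q=f(\cdot-q)$. There is $\epsilon_1>0$ such that $\rho^{-1}\le\delta^{-1+2\epsilon_1}$ on the support of $f_q$.

\textbf{Step 1: Translation in time and space.} Testing \eqref{eq:speed} with $f_q/\rho$ gives
\[
|\nu_\tau(f_q)-\nu_0(f_q)|\le CR\,\delta^{2\epsilon_1}\qquad(|\tau|\le1).
\]
Since $|\mathbf H|\le|\phi|+|x|/2$, for a unit vector $e$ we have
\[
\Big|\int_M\langle Df_q,e\rangle\Big|=\Big|\int_M\langle Df_q-f_q\mathbf H,e^\perp\rangle\Big|\le CR\Big(\int_{M\cap\operatorname{spt}f_q}|e^\perp|^2\Big)^{1/2}.
\]
If $e\in\R^m$, the right side is at most $CR\delta^{\epsilon_1}$ by Proposition \ref{prop:split}. By Lemma \ref{lem:ends}, the same holds for $e=b_j$ when the support lies over $\mathcal K_j\setminus B_{r_0+2}$. Moving $q$ a distance at most $R$ in these directions therefore changes $\nu_0(f_q)$ by $O(R^2\delta^{\epsilon_1})=o(1)$.

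\textbf{Step 2: Limits about distant points.} Let $|q_i|\le\kappa_2R$ and $|\tau|\le1$. We claim that $\nu_\tau-q_i$ converges weakly to:
\begin{enumerate}
\item $\Sigma$, if $q_i\in\R^m$;
\item a multiplicity one plane independent of $\tau$, if $q_i=(s_ib_j,y_i)$ with $s_i\to\infty$;
\item zero, if $\operatorname{dist}(q_i,\Gamma_a\times\R^m)\to\infty$.
\end{enumerate}
By Step 1 it suffices to take $\tau=0$. For (1), move $q_i$ to the origin and use \eqref{eq:seq}. For (2), move $y_i$ to $0$ and then $s_i$ to a large constant depending on $f$. The limit is the plane containing the $j$th end of $\Sigma$. For (3), note that $G\ge1$ on the support of $f_{q_i}$, and use Lemma \ref{lem:ends}.

\textbf{Step 3: Regularity.} The unrescaled flow satisfies $\mu_t-q_i=\sqrt{-t}\,(\nu_\tau-q_i/\sqrt{-t})$, where $t=-e^{-\tau}$. Each of the three conditions on $q_i$ is preserved under multiplication by a positive constant. So for $|q_i|\le\kappa_1R$ and $t$ near $-1$, the flows $\mu_t-q_i$ converge respectively to $\sqrt{-t}\,\Sigma$, a static plane, or the empty flow. Lemma \ref{lem:local} applies.

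Every sequence in $B_{\kappa R+1}$ has a subsequence within bounded distance of a sequence of one of these types. Hence $M$ is uniformly close to $\Gamma_a\times\R^m$, piece by piece in $C^{1,\alpha/2}$, on unit balls throughout this region. The local graph representations are unique, so they agree on overlaps. In particular $\sup|JU|\to0$. Estimate \eqref{eq:H1} follows from Lemma \ref{lem:weighted} and Proposition \ref{prop:split}, after running the argument with a slightly larger $\kappa$.
\end{proof}

On each unit ball meeting $\Omega(R/2)$, \eqref{eq:H1} bounds the unweighted integral of $|v|^2$ by $\delta^{1/2}$. Interpolation with the $C^{1,\alpha/2}$ bound gives $c_1\in(0,\frac12)$ such that
\begin{equation}\label{eq:sup}
|Jv|\le C\delta^{c_1}\qquad\text{on }\Omega(R/2).
\end{equation}

\section{The Gaussian area}\label{s:area}

Fix $\kappa\in(\frac12,1)$ with $\kappa(1+\vartheta)>1$, where $\vartheta$ is the exponent in \eqref{eq:loj}.

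\subsection{Improving the cross-section}

So far we know only that $|\nabla\cE(a)|\le C\delta^{1/2}$. A small change of $a$ nearly doubles the exponent.

\begin{lemma}\label{lem:grad}
There is $a'$ with $|a'-a|\le C\delta^{1/2}$ and $|\nabla\cE(a')|\le\delta^\kappa$.
\end{lemma}

\begin{proof}
Let $\xi(r,y)$ cut off between $\Omega(\kappa R)$ and $\Omega(\kappa R+1)$. We use Proposition \ref{prop:ext} with a larger value of $\kappa$. Put $a'=a+\bev(\xi v)$, so that $|a'-a|\le C\delta^{1/2}$ by \eqref{eq:H1}.

Let $Z$ be the derivative of $U_a$ in a unit direction $\dot a$. Then $|JZ|\le C$ and $|J(\xi Z)|\le CR$. Take $V=\xi Z$ in \eqref{eq:weak} and expand about $U_a$. By \eqref{eq:model} and \eqref{eq:H1},
\begin{equation}\label{eq:expand}
\lambda\cdot\bev(\xi Z)+\int_\Sigma\cF''(JU_a)\big(Jv,J(\xi Z)\big)\rho=O(R\delta).
\end{equation}
The set where $\xi\neq1$ has Gaussian measure at most $R^C\delta^{\kappa^2}$, and likewise $\bev(\xi Z)=\dot a+O(R^C\delta^{\kappa^2})$. Moving $\xi$ from $Z$ to $v$ in the integral costs at most
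\[
CR\int_\Sigma|\nabla\xi|\,(|v|+|Jv|)\rho\le R^C\delta^{(1+\kappa^2)/2}.
\]
Differentiating \eqref{eq:model} in $a$ gives
\[
\int_\Sigma\cF''(JU_a)\big(J(\xi v),JZ\big)\rho=D^2\cE(a)(\dot a,a'-a).
\]
Since $|\lambda|\le C\delta^{1/2}$, \eqref{eq:expand} becomes $|\nabla\cE(a)+D^2\cE(a)(a'-a)|\le R^C\delta^{(1+\kappa^2)/2}$. The vector on the left is $\nabla\cE(a')+O(\delta)$, and $(1+\kappa^2)/2>\kappa$.
\end{proof}

\subsection{The outer region}

For $k\ge1$ define
\[
g_k(s)=-s^{1-k}e^{s^2/4}\int_s^\infty t^{k-1}e^{-t^2/4}dt=-\frac2s\int_0^\infty\Big(1+\frac{4u}{s^2}\Big)^{\frac{k-2}2}e^{-u}du .
\]
Then $g_k'+(\frac{k-1}s-\frac s2)g_k=1$, and $s|g_k|+s^2|g_k'|\le C$ for $s\ge1$. Put $S=R/10$, and let $\zeta$ be a cutoff equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. Set $\psi_k(s)=\zeta(s/S)g_k(s)$ and
\[
\chi_k=1-\psi_k'-\Big(\frac{k-1}s-\frac s2\Big)\psi_k=1-\zeta(s/S)-S^{-1}\zeta'(s/S)\,g_k .
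\]
The function $\chi_k$ equals $1$ on $[0,S]$, vanishes on $[2S,\infty)$, and satisfies $|\chi_k|+S|\chi_k'|\le C$. By construction,
\begin{equation}\label{eq:mean}
\int_0^\infty(1-\chi_k)\,s^{k-1}e^{-s^2/4}\,ds=0 .
\end{equation}
Let $\chi=\chi_m(|y|)\,\chi_1(|z|)$. Its support lies in $B_{3R/10}$.

\begin{lemma}\label{lem:outer}
We have $\big|F(M)-\int_M\chi\rho\big|\le C\delta R^{-4}$.
\end{lemma}

\begin{proof}
For $X=\psi_m(|y|)\,y/|y|$ we have $|DX|\le CR^{-2}$, and so
\[
\dv_\rho X=1-\chi_m(|y|)+O(R^{-2}w^2),\qquad|X^\perp|\le Cw .
\]
The error term vanishes for $|y|\le S$. Lemma \ref{lem:pohozaev} and Proposition \ref{prop:split} give $\int_{|y|\ge S}w^2\rho\le C\delta R^{-2}$. By \eqref{eq:fv}, therefore,
\[
\Big|\int_M\big(1-\chi_m(|y|)\big)\rho\Big|\le C\delta R^{-4}+C\delta^{3/2}.
\]

Next take $X=\chi_m(|y|)\,\psi_1(|z|)\,\hat z$, and put $\sigma=|\hat z^\perp|$. Since $\dv_Mz=1+w^2$,
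\[
\dv_M(\psi_1\hat z)=\psi_1'\,(1-\sigma^2)+\frac{\psi_1}{|z|}(w^2+\sigma^2).
\]
Also $|\langle\nabla^M\chi_m,\hat z\rangle|=|\langle(D\chi_m)^\perp,\hat z^\perp\rangle|\le CR^{-1}w\sigma$. Hence
\[
\dv_\rho X=\chi_m(|y|)-\chi+O\big(R^{-2}(w^2+\sigma^2)\big),\qquad|X^\perp|\le C\sigma .
\]
Here $X$ and the error term vanish for $|z|\le S$. By \eqref{eq:G} and Lemmas \ref{lem:pohozaev} and \ref{lem:ends}, we have $\int_{|z|\ge S}(w^2+\sigma^2)\rho\le C\delta R^{-2}$. Apply \eqref{eq:fv} again and add the two estimates.
\end{proof}

\subsection{The inner region}

\begin{lemma}\label{lem:inner}
We have $\big|\int_M\chi\rho-\cE(a')\big|\le C\delta R^{-3}$.
\end{lemma}

\begin{proof}
Put $v'=U-U_{a'}$. Since $|J(v'-v)|\le C\delta^{1/2}$, both \eqref{eq:H1} and \eqref{eq:sup} hold for $v'$.

Where $r\ge r_0+1$, we have $\cF\ge|\partial_s\Phi|\ge\partial_s|\Phi|=1$, with equality for a radial half-plane. So $\cF(JU_{a'})=1$ and $\cF'(JU_{a'})=0$ there. The graph map preserves $\chi$. Using \eqref{eq:mean} and then the trapezoid rule,
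\begin{align*}
\int_M\chi\rho-\cE(a')&=\int_\Sigma\chi\big(\cF(JU)-\cF(JU_{a'})\big)\rho\\
&=\frac12\int_\Sigma\big(\cF'(JU)+\cF'(JU_{a'})\big)(\chi Jv')\,\rho+O\Big(\int_\Sigma|\chi||Jv'|^3\rho\Big).
\end{align*}
The last term is $O(\delta^{1+c_1})$.

Write $\chi Jv'=J(\chi v')-P$, where $P=(0,v'\otimes\nabla\chi)$. By \eqref{eq:weak}, \eqref{eq:model} and Lemma \ref{lem:grad}, the term $J(\chi v')$ contributes $O(\delta^{3/2}+\delta^{\kappa+1/2})$.

For the other term, $\cF'(JU_{a'})P=0$. Indeed, $\cF$ is even in $\nabla_yU$, and $\partial_s\chi$ is supported where $\cF'(JU_{a'})=0$. Since $|\nabla\chi|\le C/R$ and $\nabla\chi$ is supported in $|x|\ge S$, the contribution of $P$ is at most
\[
C\int_\Sigma|\nabla\chi||v'||Jv'|\rho\le CR^{-3}\int_{\Omega(R/2)}|x|^2|v'||Jv'|\rho\le C\delta R^{-3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:loj}]
By \eqref{eq:loj} and Lemma \ref{lem:grad}, $|\cE(a')-F(\Sigma)|\le C\delta^{\kappa(1+\vartheta)}$, and this exponent exceeds $1$. Together with Lemmas \ref{lem:outer} and \ref{lem:inner}, this proves \eqref{eq:goal}.
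\end{proof}

\section{Uniqueness of tangent flows}\label{s:final}

\subsection{Remaining close to the cylinder}

For a rescaled flow, write $E(\tau)=F(\nu_\tau)-F(\Sigma)$.

\begin{proposition}\label{prop:trap}
There are $\epsilon_0,C>0$ with the following property. Let $\nu_\tau$ be the rescaled flow about a point of density at least $F(\Sigma)$. If $d(\nu_T,\Sigma)\le\epsilon_0$, then for all $\tau>T$,
\[
d(\nu_\tau,\nu_T)\le C|\log E(T)|^{-1/2},\qquad E(\tau)\le\frac C{\tau-T}.
\]
The first bound is read as $0$ if $E(T)=0$.
\end{proposition}

\begin{proof}
Put $E_j=E(T+3j)\ge0$ and $\delta_j=(E_j-E_{j+1})^{1/2}$. Note that $E_0\le\epsilon_0$. Let $\epsilon$ be as in Theorem \ref{thm:loj}.

Suppose that $d(\nu_\tau,\Sigma)\le\epsilon$ on $[T,T+3k]$. The theorem gives $E_{j+1}\le C\delta_j|\log\delta_j|^{-3/2}$ for $j<k$; when $\delta_j=0$, let $\delta\to0$ in it. By Lemma \ref{lem:discrete}, $\sum_{j<k}\delta_j\le C|\log E_0|^{-1/2}$. Since $\delta_k\le\epsilon_0^{1/2}$, estimate \eqref{eq:speed} gives
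\[
d(\nu_\tau,\Sigma)\le\epsilon_0+C|\log\epsilon_0|^{-1/2}+C\epsilon_0^{1/2}\qquad\text{on }[T,T+3k+3].
\]
This is at most $\epsilon$ if $\epsilon_0$ is small. By induction the closeness holds for all $k$. Both conclusions now follow from Lemma \ref{lem:discrete} and \eqref{eq:speed}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:general}]
There are times $\tau_i\to\infty$ with $\nu_{\tau_i}\to\Sigma$. In particular $\Theta(X_0)=F(\Sigma)$. Proposition \ref{prop:trap} with $T=\tau_i$ shows that $\sup_{\tau\ge\tau_i}d(\nu_\tau,\Sigma)\to0$, and that $E(\tau)\le C/\tau$. Now apply the proposition at an arbitrary large $T$ and let $\tau\to\infty$. This gives $d(\nu_T,\Sigma)\le C(\log T)^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The flow is junction regular by Theorem \ref{thm:reg}, and $\Gamma$ is nonresonant by Lemma \ref{lem:nonres}. So Theorem \ref{thm:general} applies.
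\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lip}]
Write $\nu^X_\tau$ for the rescaled flow about $X$. Fix a large $T$. If $X$ is close to $X_0$, then $\nu^X_T$ is a small translate and dilate of some $\nu_\tau^{X_0}$ with $\tau\ge T-1$, and so is close to $\Sigma$. By Proposition \ref{prop:trap}, it follows that $\nu_{\tau_i}^{X_i}\to\Sigma$ whenever $X_i\to X_0$, $\Theta(X_i)\ge\Theta(X_0)$ and $\tau_i\to\infty$.

Suppose that pairs $X_i,X_i'\to X_0$ violate the claimed inequality. Translate $X_i$ to the origin, and dilate so that $X_i'$ is at parabolic distance $1$. Along a subsequence, $X_i'$ converges to a point $(z',y',t')$ with $(z',t')\ne0$. Computing the limit flow from each of the two centres gives
\[
\sqrt{-t}\,\Gamma=z'+\sqrt{t'-t}\;\Gamma\qquad\text{for }t<\min(0,t').
\]
Comparing maximal curvatures gives $t'=0$. The union of the curved edges is compact and nonempty, so $z'=0$ as well. This is a contradiction.
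\end{proof}

\appendix

\section{Shrinkers with one cell}\label{a:nonres}

\begin{lemma}\label{lem:nonres}
A regular shrinker $\Gamma\subset\R^2\subset\R^p$ with one cell is nonresonant.
\end{lemma}

\begin{proof}
Let $u$ be an eigenfield with eigenvalue $\frac12$. Its components in and orthogonal to $\R^2$ are separately eigenfields.

A scalar component $h$ orthogonal to $\R^2$ solves $(\rho_1h')'=0$. At each junction it is continuous and $\sum_jh_j'=0$. On a half-line, the condition $h\in L^2(\rho_1)$ forces $h'=0$. Integrating by parts over the bounded edges gives $\int|h'|^2\rho_1=0$, so $h$ is constant.

Now let $u$ take values in $\R^2$. A straight edge lies on a line through the origin. If a bounded edge were straight, each of its two endpoints would also lie on a second such line, namely that of the attached half-line. Both endpoints would then be the origin, which is impossible. As $|\bk|e^{-|z|^2/4}$ is constant along each edge, $\bk$ never vanishes on a bounded edge. On such an edge, the fields $e^\perp$ with $e\in\R^2$ therefore span the two-dimensional solution space of $Lu=\frac12u$. So $u=e^\perp$, for a vector $e$ that may depend on the edge.

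At a junction, write the three summands in \eqref{eq:junction} as $c_j\mathbf n_j$, where $\mathbf n_j$ is the rotation of $\bt_j$ by $90^\circ$. Their sum vanishes only if $c_1=c_2=c_3$. On the half-line, $\bk=0$ and $u$ is constant, as above. So all the $c_j$ vanish.

On an adjacent bounded edge, $\nabla_s^\perp e^\perp=-\langle e,\bt\rangle\bk$, and hence $\langle V-e,\bt\rangle=0$. Also $(V-e)^\perp=0$, so $e=V$. Thus $e$ is the same on all bounded edges, and $u=e^\perp$ on the half-lines too.
\end{proof}

\section{Summing the discrete inequality}\label{a:discrete}

The following is the standard summation argument for Kurdyka--{\L}ojasiewicz inequalities \cite{Kur98}.

\begin{lemma}\label{lem:discrete}
Let $e^{-2}\ge E_0\ge\dots\ge E_k\ge0$, with $k\geq1$, and put $\delta_j=(E_j-E_{j+1})^{1/2}$. Suppose that $E_{j+1}\le C_0\delta_j|\log\delta_j|^{-3/2}$ for $j<k$, where the right side is $0$ if $\delta_j=0$. Then, with $C$ depending only on $C_0$,
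\[
\sum_{j<k}\delta_j\le C|\log E_0|^{-1/2},\qquad E_k\le C/k .
\]
\end{lemma}

\begin{proof}
If $\delta_j=0$ then $E_j=0$, so consider only indices with $\delta_j>0$. Adding $\delta_j^2$ to the hypothesis gives $E_j\le C\delta_j|\log\delta_j|^{-3/2}$. Since $\delta_j\le E_j^{1/2}$, it follows that $\delta_j\ge cE_j|\log E_j|^{3/2}$. The function $s|\log s|^{3/2}$ increases on $(0,e^{-2}]$, so
\[
\delta_j=\frac{E_j-E_{j+1}}{\delta_j}\le C\int_{E_{j+1}}^{E_j}\frac{ds}{s|\log s|^{3/2}} .
\]
Summing over $j$ proves the first claim. For the second, $E_j-E_{j+1}\ge cE_j^2$, so $E_{j+1}^{-1}-E_j^{-1}\ge c$ as long as $E_{j+1}>0$.
\end{proof}

\end{document}
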